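# The multi-species Landau–Coulomb system does not blow up for mass ratios up to three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatially homogeneous Landau system with Coulomb interactions, for any number of species with arbitrary charges and densities. If no mass exceeds three times another, the mass-weighted Fisher information is nonincreasing, and Schwartz data of any size give global smooth solutions that relax to equilibrium. Earlier results required an interaction exponent $\gamma\ge-\sqrt8$ and so excluded the Coulomb value $\gamma=-3$. The proof rests on an exact sum-of-squares formula for the Fisher dissipation between two different densities. The same formula gives large-data global regularity for the inhomogeneous Landau–Coulomb equation with delocalized collisions. We also show that monotonicity fails for large finite mass ratios.

## 1. Introduction

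Fix masses $m_1,\dots,m_N>0$ and couplings $c_{ij}=c_{ji}>0$. Put $\theta_i=1/m_i$ and

$$
a(z)=\frac{\Pi(z)}{|z|},\qquad \Pi(z)=\mathrm{Id}-\frac{z\otimes z}{|z|^2},\qquad D_{ij}=\theta_i\nabla_v-\theta_j\nabla_w,
$$

$$
Q_{ij}(f,g)(v)=\theta_i\nabla_v\cdot\int_{\mathbb R^3}a(v-w)\,D_{ij}\big[f(v)g(w)\big]\,dw .
$$

The homogeneous Landau–Coulomb system is

$$
\partial_tf_i=\sum_jc_{ij}Q_{ij}(f_i,f_j).\tag{1}
$$

We also study the inhomogeneous system with delocalized ("fuzzy") collisions,

$$
\partial_tf_i+v\cdot\nabla_xf_i=\sum_jc_{ij}Q_{ij}(f_i,\kappa*_xf_j),\qquad x\in\mathbb T^3,\tag{2}
$$

where $\kappa$ is smooth, even and positive, with $\int\kappa=1$. The solutions of (1) are the $x$-independent solutions of (2). Both systems conserve each $\int f_i$, the total momentum and the total energy.

### Previous results

The literature considers kernels $|z|^{\gamma+2}\Pi(z)$. The physical case is $\gamma=-3$.

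- Gualdani and Zamponi [GZ] and Lin, Wang and Wu [LWW] studied linearized mixtures for $\gamma\in[-2,1]$.
- Guillen and Silvestre [GS] proved that the Fisher information decreases for one species, including when $\gamma=-3$. Hence the homogeneous single-species equation does not blow up.
- Junné, Winter and Yoldaş [JWY] and Zhu [Z] extended monotonicity to mixtures whose cross-interactions have $\gamma\ge-\sqrt8$, and [JWY] deduced global existence. Below this threshold, [JWY] treats the limit model in which one mass is infinite. Monotonicity fails there, and they obtain global solutions from a different functional, under a condition on the data when $\gamma=-3$. They state well-posedness for finite mass ratios and $\gamma<-\sqrt8$ as an open problem.
- Gualdani, Guillen, Pavlović, Tasković and Zamponi [GGPTZ] constructed global smooth solutions of the fuzzy equation for less singular potentials ($-\sqrt7\le\gamma\le0$, as reported in [C]). Caja-Lopez [C] proved conditional uniqueness for the fuzzy and multi-species equations down to $\gamma=-3$.

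The threshold $\sqrt8$ comes from a Bakry–Émery inequality on $\mathbb S^2$, whose constant must be at least $\gamma^2/4$. The sharp constant is $2$, while the Coulomb case needs $9/4$. For one species, exchange symmetry restricts the inequality to even functions, for which the constant is larger. Two different densities have no such symmetry.

### New results

Let $\mathcal S$ be the space of smooth functions of $(x,v)$, or of $v$ alone, all of whose derivatives decay rapidly in $v$. *Data* are nonnegative, nonzero functions $f_i^{\rm in}\in\mathcal S$. *Solutions* are nonnegative and $C^1$ in time with values in $\mathcal S$. Define

$$
\mathcal I=\sum_i\theta_i\int\frac{|\nabla_vf_i|^2}{f_i},
$$

where the integrand is zero on $\{f_i=0\}$. Our hypothesis on the masses is

$$
\max_im_i\le3\min_im_i.\tag{M}
$$

**Theorem A.** Assume (M). For all data, (1) has a unique global solution, and $\mathcal I$ is nonincreasing. As $t\to\infty$,

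$$
f_i(t)\to n_i\Big(\frac{m_i}{2\pi T}\Big)^{3/2}e^{-m_i|v-\bar v|^2/2T}\quad\text{in }L^p,\ 1\le p<3,
$$

where $n_i,\bar v,T$ are determined by the conservation laws.

**Theorem B.** Assume (M), which is automatic if $N=1$. For all data, (2) has a unique global solution. It satisfies $\sqrt{\mathcal I(t)}\le\sqrt{\mathcal I(0)}+Ct$, with $C$ independent of $t$.

**Theorem C.** There is $M_*<\infty$ with the following property. If $N=2$ and $m_2/m_1\ge M_*$, then for any couplings some solution of (1) has $\mathcal I(t)>\mathcal I(0)$ for all small $t>0$.

Condition (M) covers deuterium–tritium–alpha mixtures, mixtures of the three hydrogen isotopes, electron–positron plasmas, and the charge states of a single element. It does not cover electron–ion mixtures, and **global regularity for arbitrary mass ratios is not proved here**. Theorem C shows that monotonicity requires some restriction on the masses. We do not claim that $3$ is optimal.

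### The idea

We use the doubling of variables of [GS], with the mass weights of [JWY, Z]. Those proofs estimate the dissipation on each collision sphere separately. We use in addition that the pair density is a product, so its logarithm solves $\nabla_v\nabla_wu=0$. This equation converts derivatives in the relative velocity into derivatives in the centre-of-mass velocity. The dissipation in the latter variable, which is discarded in the earlier proofs, then makes up for the gap between $2$ and $9/4$.

## 2. The two-particle identity

Write $\langle v\rangle=(1+|v|^2)^{1/2}$. Call a smooth $f>0$ on $\mathbb R^3$ *admissible* if $(\langle v\rangle+\sum_{k=1}^3|\nabla^k\log f|)^{20}f$ is bounded. This decay, together with $a\in W^{1,1}_{\rm loc}$, justifies the integrations by parts in this section.

### 2.1. Coordinates

Fix admissible $f,g$ with inverse masses $\theta_1,\theta_2$. Put $\theta=\theta_1+\theta_2$, $F=f(v)g(w)$, $u=\log F$, and

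$$
z=v-w,\qquad y=\frac{\theta_2v+\theta_1w}{\sqrt{\theta_1\theta_2}},\qquad \beta=\frac{\theta_1-\theta_2}{\sqrt{\theta_1\theta_2}}.
$$

Then

$$
\theta\nabla_z=D_{12},\qquad \theta\nabla_y=\sqrt{\theta_1\theta_2}\,(\nabla_v+\nabla_w),\qquad \theta_1\Delta_v+\theta_2\Delta_w=\theta\Delta_{z,y}.
$$

Note that $\beta^2\le4/3$ if and only if $1/3\le m_1/m_2\le3$.

For a coordinate derivative $\partial$, a constant-coefficient gradient $D$ and a symmetric matrix field $\alpha$, two integrations by parts give

$$
\int\big(-2\partial^2u-(\partial u)^2\big)D\cdot(\alpha DF)
=2\int\alpha Du\cdot\partial(F\partial Du)
=-2\int F\,\partial(\alpha Du)\cdot\partial Du.\tag{3}
$$

The first variation of $\int|\nabla f|^2/f$ is $\psi_f=-2\Delta\log f-|\nabla\log f|^2$. The two marginals of $\theta^2\nabla_z\cdot(a\nabla_zF)$ are $Q_{12}(f,g)$ and $Q_{21}(g,f)$. Summing (3) over the six coordinates $(z,y)$ therefore gives

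$$
\theta_1\!\int\psi_fQ_{12}(f,g)+\theta_2\!\int\psi_gQ_{21}(g,f)=-2\theta^3\mathcal D,\qquad
\mathcal D:=\iint F\sum_\partial\partial(a\nabla_zu)\cdot\partial\nabla_zu\,dv\,dw.\tag{4}
$$

Let $H=\nabla_z^2u$, $S=\nabla_y\nabla_zu$ and $U=\nabla_y^2u$. With $P=\nabla^2\log f(v)$ and $R=\nabla^2\log g(w)$,

$$
\theta^2H=\theta_1^2P+\theta_2^2R,\qquad
\theta^2S=\sqrt{\theta_1\theta_2}\,(\theta_1P-\theta_2R),\qquad
\theta^2U=\theta_1\theta_2(P+R).
$$

Thus $H,S,U$ are symmetric, and their gradients in $z$ or in $y$ are totally symmetric 3-tensors. Moreover,

$$
H=U+\beta S,\qquad\text{hence}\qquad \partial_{z_k}H=\partial_{y_k}(S+\beta H).\tag{5}
$$

### 2.2. Statement

Write $z=r\sigma$ with $|\sigma|=1$. For a matrix $K$, let $\operatorname{tr}_\perp K=\operatorname{tr}(\Pi K)$. Let $K^\circ$ be the symmetric trace-free part of $\Pi K\Pi$, viewed as a matrix on the plane $\sigma^\perp$. Set

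$$
\rho=\sigma\cdot\nabla_zu,\qquad \tau=\Pi\nabla_zu,\qquad \zeta=\Pi\nabla_yu,\qquad h=\Pi H\sigma=\partial_r\tau,
$$

$$
X=(\tau\otimes\tau)^\circ,\qquad B=(S+\zeta\otimes\tau)^\circ,\qquad s=\operatorname{tr}_\perp S,\qquad b=s+\zeta\cdot\tau.
$$

In particular $|X|^2=|\tau|^4/2$.

For fixed $r>0$, let $\mathbb E[\varphi]$ be the integral of $\varphi F$ over $(\sigma,y)\in\mathbb S^2\times\mathbb R^3$. We include the constant Jacobian, so that $\iint\varphi F\,dv\,dw=\int_0^\infty r^2\,\mathbb E[\varphi]\,dr$. Put $e(r)=\mathbb E|\tau|^2$.

**Theorem 1.** For all masses,

$$
\mathcal D=\tfrac12e(0^+)+\int_0^\infty r\,\mathbb E\big[|\Pi S\sigma|^2+|h|^2+\mathcal P\big]\,dr,
$$

where

$$
\begin{aligned}
\mathcal P={}&\Big|H^\circ+\frac X6+\frac{\beta B}2\Big|^2+\frac{4-3\beta^2}{12}|B|^2+\frac1{12}|B+3S^\circ|^2+\frac16\Big|S^\circ-\frac{\beta X}4\Big|^2\\
&+\frac1{12}\Big(b+\frac{3s}2\Big)^2+\frac1{16}\Big(s-\frac{2\beta}3|\tau|^2\Big)^2+\frac{64-19\beta^2}{288}|X|^2.
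\end{aligned}
$$

In particular, $\mathcal D\ge0$ if $1/3\le m_1/m_2\le3$.

The proof occupies the rest of this section. We use the abbreviations

$$
p=\frac{\mathbb E[\tau\cdot h]}r,\qquad q=-\frac{\mathbb E[\rho|\tau|^2]}r,\qquad
\Gamma=\mathbb E\big[2|H^\circ|^2+\tfrac32H^\circ\!:\!X+\tfrac12|X|^2\big].
$$

Since $\partial_rF=\rho F$ and $\partial_r\tau=h$,

$$
e'=r(2p-q).\tag{6}
$$

In Sections 2.3 and 2.4, indices refer to an orthonormal basis of $\sigma^\perp$ unless stated otherwise.

### 2.3. Integration on the sphere

Let $\bar\nabla$ and $\overline{\operatorname{div}}$ be the covariant derivative and divergence on the sphere $|z|=r$, with $y$ fixed. Put $n=\operatorname{tr}_\perp H-2\rho/r$ and $\ell_l=\sum_k\partial_{z_k}H_{kl}$. The second fundamental form of the sphere gives

$$
\bar\nabla\tau=H^\circ+\frac n2\Pi,\qquad \bar\nabla\rho=h+\frac\tau r,\qquad
\bar\nabla_k(\Pi H\Pi)_{lm}=\partial_{z_k}H_{lm}-\frac{\delta_{kl}h_m+\delta_{km}h_l}r.
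$$

Taking traces in the last formula, $\overline{\operatorname{div}}(\Pi H\Pi)=\ell-3h/r$ and $\bar\nabla\operatorname{tr}_\perp H=\ell-2h/r$. Hence

$$
\overline{\operatorname{div}}H^\circ=\frac\ell2-\frac{2h}r=\frac12\bar\nabla n+\frac\tau{r^2}.\tag{7}
$$

Since $\bar\nabla F=F\tau$, every tangent field $V$ satisfies $\mathbb E[\overline{\operatorname{div}}V+\tau\cdot V]=0$. The choices $V=|\tau|^2\tau$, $\rho\tau$, $H^\circ\tau$ and $n\tau$ give, respectively,

$$
\mathbb E[n|\tau|^2]=-\mathbb E[H^\circ\!:\!X+|X|^2],\tag{8}
$$

$$
\mathbb E[\rho n]/r=q-p-e/r^2,\tag{9}
$$

$$
\mathbb E[\tau\cdot\overline{\operatorname{div}}H^\circ]=-\mathbb E[|H^\circ|^2+H^\circ\!:\!X],\tag{10}
$$

$$
\mathbb E[\tau\cdot\bar\nabla n]=-\mathbb E[n^2+n|\tau|^2].\tag{11}
$$

Insert the second form of (7) into (10), and use (11) and (8). This gives the Bakry–Émery inequality [BE] with its remainder:

$$
\mathbb E\big[|H^\circ|^2+\tfrac12n^2\big]-e/r^2=\Gamma.\tag{12}
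$$

Inserting the first form of (7) into (10) gives

$$
2p=\mathbb E\big[|H^\circ|^2+H^\circ\!:\!X+\tfrac12\tau\cdot\ell\big].\tag{13}
$$

In Cartesian coordinates of $\mathbb R^3$ we have $\partial_ka_{ij}=-(\sigma_i\Pi_{jk}+\sigma_j\Pi_{ik}+\sigma_k\Pi_{ij})/r^2$. Therefore

$$
\begin{aligned}
r\sum_\partial\partial(a\nabla_zu)\cdot\partial\nabla_zu
&=|\Pi S|^2+|\Pi H|^2-\frac{2\tau\cdot h+\rho\operatorname{tr}_\perp H}r\\
&=|\Pi S|^2+|h|^2+|H^\circ|^2+\frac{n^2}2+\frac{\rho n-2\tau\cdot h}r.
\end{aligned}
$$

By (9) and (12),

$$
\mathcal D=\int_0^\infty r\Big(\mathbb E\big[|\Pi S|^2+|h|^2\big]+\Gamma+q-3p\Big)dr.\tag{14}
$$

By (6), $q-3p=\frac12q-2p-e'/(2r)$. Also $e(\infty)=0$ and $|\Pi S|^2=|\Pi S\sigma|^2+|S^\circ|^2+s^2/2$. It remains to prove that, for each $r>0$,

$$
\mathcal Q:=\mathbb E\big[|S^\circ|^2+\tfrac12s^2\big]+\Gamma+\tfrac12q-2p=\mathbb E[\mathcal P].\tag{15}
$$

### 2.4. Integration in the centre-of-mass variable

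Now fix $z$, and let $\partial_k=\partial_{y_k}$ act in the two directions of $\sigma^\perp$. Then

$$
\partial_kF=\zeta_kF,\qquad \partial_k\tau_l=S_{kl},\qquad \partial_k\zeta_l=U_{kl}.
$$

Put $\delta_k=\partial_k+\zeta_k$, so that $\mathbb E[\varphi\,\delta_k\psi]=-\mathbb E[\psi\,\partial_k\varphi]$. The matrix $G_{kl}=\delta_k\tau_l$ has trace $b$ and satisfies $G^\circ=B$. Thus every symmetric trace-free field $K$ on $\sigma^\perp$ satisfies

$$
\mathbb E[K\!:\!B]=-\mathbb E[\tau\cdot\operatorname{div}_yK].
$$

Total symmetry of the third derivatives and (5) give $\operatorname{div}_yS^\circ=\frac12\Pi\nabla_ys$ and $\operatorname{div}_y(S+\beta H)^\circ=\frac12\ell$. Direct differentiation gives $\operatorname{div}_yX=s\tau$. Consequently

$$
\mathbb E[S^\circ\!:\!B]=\tfrac12\mathbb E[sb],\qquad \mathbb E\big[X\!:\!B+s|\tau|^2\big]=0,\tag{16}
$$

and (13) becomes

$$
2p=\mathbb E\big[|H^\circ|^2+H^\circ\!:\!X-(S^\circ+\beta H^\circ)\!:\!B\big].\tag{17}
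$$

Next, the commutator $[\partial_k,\delta_l]=U_{kl}$ gives

$$
\mathbb E[\delta_k\varphi\,\delta_l\psi]=\mathbb E[\partial_l\varphi\,\partial_k\psi-U_{kl}\varphi\psi].
$$

Applying this to the components of $\tau$, we find

$$
\begin{aligned}
\mathbb E[b^2]&=\mathbb E\big[|S^\circ|^2+\tfrac12s^2-\tau\cdot U\tau\big],\\
\mathbb E[G_{kl}G_{kl}]&=\mathbb E\big[|S^\circ|^2+\tfrac12s^2-|\tau|^2\operatorname{tr}_\perp U\big],\\
\mathbb E[G_{kl}G_{lk}]&=\mathbb E\big[s^2-\tau\cdot U\tau\big].
\end{aligned}
$$

Since $2|B|^2=G_{kl}G_{kl}+G_{kl}G_{lk}-b^2$, it follows that

$$
\mathbb E|B|^2=\tfrac12\mathbb E\big[s^2-|\tau|^2\operatorname{tr}_\perp U\big].
$$

We eliminate $U$ using (5):

$$
\tau\cdot U\tau=(H^\circ-\beta S^\circ)\!:\!X+\tfrac12|\tau|^2\operatorname{tr}_\perp U,\qquad
\operatorname{tr}_\perp U=n+\frac{2\rho}r-\beta s.
$$

Let $\Lambda=\frac12(H^\circ\!:\!X+|X|^2+\beta s|\tau|^2)$. By (8), $-\frac12\mathbb E[|\tau|^2\operatorname{tr}_\perp U]=q+\mathbb E\Lambda$. The formulas for $\mathbb E|B|^2$ and $\mathbb E[b^2]$ now give two expressions for $q$:

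$$
q=\mathbb E\big[|B|^2-\tfrac12s^2-\Lambda\big],\tag{18}
$$

$$
q=\mathbb E\big[b^2-|S^\circ|^2-\tfrac12s^2+(H^\circ-\beta S^\circ)\!:\!X-\Lambda\big].\tag{19}
$$

### 2.5. Completing the squares

In $\mathcal Q$, use (17) for $2p$, and write $q/2$ as $\frac5{12}$ times (18) plus $\frac1{12}$ times (19). This gives

$$
\begin{aligned}
\mathcal Q=\mathbb E\Big[&|H^\circ|^2+\tfrac13H^\circ\!:\!X+\tfrac14|X|^2+\beta H^\circ\!:\!B+\tfrac5{12}|B|^2+S^\circ\!:\!B\\
&+\tfrac{11}{12}|S^\circ|^2-\tfrac\beta{12}S^\circ\!:\!X+\tfrac1{12}b^2+\tfrac14s^2-\tfrac\beta4s|\tau|^2\Big].
\end{aligned}
$$

By (16), we may replace $S^\circ\!:\!B$ with $\frac12S^\circ\!:\!B+\frac14sb$, and add $\frac\beta6(X\!:\!B+s|\tau|^2)$. The integrand becomes

$$
\begin{aligned}
&\big|H^\circ+\tfrac16X+\tfrac\beta2B\big|^2+\tfrac29|X|^2\\
&+\Big[\big(\tfrac5{12}-\tfrac{\beta^2}4\big)|B|^2+\tfrac12S^\circ\!:\!B+\tfrac{11}{12}|S^\circ|^2-\tfrac\beta{12}S^\circ\!:\!X\Big]\\
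&+\Big[\tfrac1{12}b^2+\tfrac14sb+\tfrac14s^2-\tfrac\beta{12}s|\tau|^2\Big].
\end{aligned}
$$

The first bracket is the sum of the second, third and fourth terms of $\mathcal P$, minus $\beta^2|X|^2/96$. The second bracket is the sum of the fifth and sixth terms, minus $\beta^2|X|^2/18$. Since

$$
\frac29-\frac{\beta^2}{96}-\frac{\beta^2}{18}=\frac{64-19\beta^2}{288},
$$

the integrand equals $\mathcal P$. This proves (15) and Theorem 1. ∎

## 3. Fisher information along solutions

For a solution of (2), put $F_{ij}=f_i(x,v)f_j(x_*,w)$ and

$$
\mathcal H=\sum_i\int f_i\log f_i,\qquad \mathcal J=\sum_i\theta_i\int\frac{|\nabla_xf_i|^2}{f_i},
$$

$$
\mathcal E=\frac12\sum_{i,j}c_{ij}\int\kappa(x-x_*)\frac{aD_{ij}F_{ij}\cdot D_{ij}F_{ij}}{F_{ij}}.
$$

The spatial Fisher information $\mathcal J$ was used for the fuzzy equation in [GGPTZ].

**Proposition 2.** Assume (M), and let $L=\max_i\theta_i\,\|\nabla\log\kappa\|_\infty^2$. Every solution of (2) satisfies, for $t_0\le t$,

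$$
\mathcal H(t)+\int_{t_0}^t\mathcal E\le\mathcal H(t_0),\qquad
(\mathcal J+L\mathcal H)(t)\le(\mathcal J+L\mathcal H)(t_0),
$$

$$
\mathcal I(t)\le\mathcal I(t_0)+2\int_{t_0}^t\sqrt{\mathcal I\mathcal J}.
$$

*Proof.* We first compute for positive, decaying functions with bounded logarithmic derivatives.

Transport preserves $\mathcal H$ and $\mathcal J$. Its contribution to $\mathcal I'$ is

$$
-2\sum_i\theta_i\int\frac{\nabla_xf_i\cdot\nabla_vf_i}{f_i}\le2\sqrt{\mathcal I\mathcal J}.
$$

Symmetrizing in the two particles shows that collisions contribute $-\mathcal E$ to $\mathcal H'$. By (4) and the evenness of $\kappa$, their contribution to $\mathcal I'$ is

$$
-\sum_{i,j}c_{ij}(\theta_i+\theta_j)^3\iint\kappa(x-x_*)\,\mathcal D\big(f_i(x,\cdot),f_j(x_*,\cdot)\big)\,dx\,dx_*.\tag{20}
$$

This is nonpositive by Theorem 1.

For $\mathcal J$, apply (3) with $\partial=\partial_{x_k}$, $D=D_{ij}$, $\alpha=\kappa a$ and $F=F_{ij}$. Young's inequality gives

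$$
-2\int F\big(\kappa\,a\,\partial Du+\partial\kappa\,a\,Du\big)\cdot\partial Du\le\frac12\int F\,\frac{(\partial\kappa)^2}\kappa\,aDu\cdot Du.
$$

Hence $\mathcal J'\le L\mathcal E$.

For a general solution on a compact time interval, apply these computations to $f_i^\varepsilon=f_i+\varepsilon\omega$, where $\omega=\langle v\rangle^{-20}$. These functions are admissible and have bounded logarithmic derivatives. By bilinearity, they solve (2) up to a source bounded by $C\varepsilon\omega$. The source changes $\mathcal H'$ by $O(\varepsilon|\log\varepsilon|)$. It changes $\mathcal I'$ and $\mathcal J'$ by at most

$$
C\sum_i\int\frac{\varepsilon\omega}{f_i^\varepsilon}\Big(|\nabla^2f_i^\varepsilon|+\frac{|\nabla f_i^\varepsilon|^2}{f_i^\varepsilon}\Big),\qquad \nabla=\nabla_{x,v}.
$$

Since $f_i\ge0$, Taylor's formula gives $|\nabla f_i|^2\le Cf_i\sup(f_i+|\nabla^2f_i|)$, with the supremum over the surrounding unit ball. So the expression in parentheses is at most $C\omega$. The integrand tends to zero where $f_i>0$. It also tends to zero almost everywhere on $\{f_i=0\}$, because $\nabla f_i$ and $\nabla^2f_i$ vanish almost everywhere on that set.

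By dominated convergence, the errors vanish as $\varepsilon\to0$, and $\mathcal H,\mathcal I,\mathcal J$ converge. Fatou's lemma handles $\mathcal E$. ∎

The conserved masses and energy bound $\mathcal H$ from below. Proposition 2 therefore gives $\int\mathcal E\,dt\le C$, $\mathcal J\le C$, and

$$
\sqrt{\mathcal I(t)}\le\sqrt{\mathcal I(0)}+Ct.\tag{21}
$$

For $x$-independent solutions $\mathcal J=0$, so $\mathcal I$ is nonincreasing. Finally, the Sobolev inequality for $\sqrt{f_i}$ gives

$$
\|f_i\|_{L^1_xL^3_v}\le C\mathcal I.\tag{22}
$$

## 4. Existence and continuation

This section uses standard energy methods and holds for all masses. Put

$$
g_i=\theta_i^2\sum_jc_{ij}\,\kappa*_xf_j,\qquad \tilde g_i=\theta_i\sum_jc_{ij}\theta_j\,\kappa*_xf_j,
$$

and let $A_i=a*_vg_i$ and $\mathbf b_i=\operatorname{div}_v(a*_v\tilde g_i)$. Since $\operatorname{div}a=-2z/|z|^3$, we have $\operatorname{div}_v\mathbf b_i=-8\pi\tilde g_i$. Dropping the index $i$, equation (2) says that $\varphi=f_i$ solves

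$$
\partial_t\varphi+v\cdot\nabla_x\varphi=\nabla_v\cdot(A\nabla_v\varphi-\mathbf b\varphi).\tag{23}
$$

Let $\|\varphi\|_{m,k}=\|\langle v\rangle^k\varphi\|_{H^m_{x,v}}$. On $H^m$ we use the norm $(\|\psi\|_2^2+\sum_\partial\|\partial^m\psi\|_2^2)^{1/2}$, where $\partial$ runs over the six coordinate derivatives. Set

$$
Y_p(f)=1+\|f\|_{L^1}+\|f\|_{L^2_xH^p_v}.
$$

**Proposition 3.** For all data, (2) has a unique maximal solution on an interval $[0,T_*)$. If $T_*<\infty$, then $\int_0^{T_*}Y_2(f)\,dt=\infty$.

*Proof.* **Coefficient bounds.** A *coefficient of order $n$* is a finite sum of terms $\chi(v)\,\partial^\alpha_{x,v}(a_{kl}*_v\kappa*_xf_j)$, where $|\alpha|\le n$ and $\chi$ is bounded with all its derivatives.

Split $a=a_0+a_1$ using a smooth cutoff near $0$. Then $|\hat a_0(\xi)|\lesssim\langle\xi\rangle^{-2}$, and $a_1$ is bounded with all its derivatives. Derivatives in $x$ fall on $\kappa$. So a coefficient $E$ of order $n\le p+2$ satisfies

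$$
\sup_x\|E\|_{L^\infty_v+H_v^{p+2-n}}\lesssim\|f\|_{L^1}+\|f\|_{L^2_xH^p_v}.\tag{24}
$$

In particular, coefficients of order at most $2$ are bounded by $CY_2$.

**The linear estimate.** Let $f\ge0$ be continuous in time with values in $\mathcal S$, and let $\varphi$ solve (23). We claim that for $m\ge2$,

$$
\frac d{dt}\|\varphi\|_{m,k}\le C_{m,k}\sum_{p=2}^mY_p(f)\,\|\varphi\|_{m+2-p,k}.\tag{25}
$$

The function $\psi=\langle v\rangle^k\varphi$ solves

$$
\partial_t\psi+v\cdot\nabla_x\psi=\nabla_v\cdot(A\nabla_v\psi)+E_1\cdot\nabla_v\psi+E_2\psi,
$$

where $E_n$ has order $n$. Apply $\partial^m$ and test against $\partial^m\psi$. The leading diffusion term is nonpositive. The other two terms with more than $m$ derivatives on $\psi$ become, after integration by parts,

$$
\frac m2\int\partial^2A\,\nabla_v\partial^{m-1}\psi\cdot\nabla_v\partial^{m-1}\psi-\frac12\int(\operatorname{div}_vE_1)|\partial^m\psi|^2.
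$$

These terms and the transport commutator are bounded by $CY_2\|\psi\|_{H^m}^2$.

Each remaining term in the differentiated equation is a coefficient of order $n\in[2,m+2]$ times a derivative of $\psi$ of order $m+2-n$. Take $p=\min(n,m)$ and $j=p+2-n\in\{0,1,2\}$. By (24) and the product rule $H^j\cdot H^{2-j}\subset L^2$ on $\mathbb R^3$, such a term has $L^2$ norm at most $CY_p\|\psi\|_{H^{m+2-p}}$. This proves (25). The same computation without derivatives gives $\frac d{dt}\|\varphi\|_{0,k}\le CY_2\|\varphi\|_{0,k}$.

To solve (23), add $\delta\Delta_{x,v}\varphi$ and replace the transport velocity with $v/\langle\delta v\rangle$. The resulting equation is uniformly parabolic with bounded smooth coefficients, and it preserves nonnegativity. The estimates are uniform in $\delta$. Letting $\delta\to0$ gives a unique nonnegative solution with values in $\mathcal S$.

**Iteration.** Let $f^0=f^{\rm in}$, and let $f^{n+1}$ solve (23) with data $f^{\rm in}$ and coefficients built from $f^n$. We have $Y_p(f)\lesssim1+\|f\|_{p,2}$. So (25) with $m=k=2$ bounds the iterates on an interval whose length depends only on $\|f^{\rm in}\|_{2,2}$. It then bounds $\|f^n\|_{2,k}$ for every $k$.

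For $m\ge3$, the right side of (25) is linear in the norms of order $m$. By induction, every $\|f^n\|_{m,k}$ is bounded on the same interval.

By (24) with $p=0$, the differences $d^n=f^{n+1}-f^n$ satisfy

$$
\frac d{dt}\|d^n\|_{0,2}\le C\big(\|d^n\|_{0,2}+\|d^{n-1}\|_{0,2}\big).
$$

The iterates therefore converge, in $\mathcal S$ by interpolation. The same difference estimate gives uniqueness. If $\int_0^{T_*}Y_2<\infty$, then (25) bounds $\|f\|_{2,2}$, and the solution extends past $T_*$. ∎

**Proposition 4.** If $T_*<\infty$, then $\|f(t)\|_{L^1_xL^3_v}$ is unbounded on $[0,T_*)$.

*Proof.* Suppose it is bounded. All constants below are uniform on $[0,T_*)$.

**Step 1: coefficients.** The functions $g,\tilde g$ and their $x$-derivatives are bounded in $L^\infty_x(L^1\cap L^3)_v$. Hence $A$ and $\nabla_xA$ are bounded. By the Hardy–Littlewood–Sobolev inequality, $\nabla_vA$, $\mathbf b$ and $\nabla_x\mathbf b$ are bounded in $L_x^\infty L^q_v$ for $3/2<q<\infty$. By the Calderón–Zygmund inequality, $\nabla_v\mathbf b$ is bounded in $L^\infty_xL^3_v$.

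Since $\kappa>0$, the function $g(x,\cdot)$ has mass at least some $\mu>0$, and it has bounded second moment. So a fixed ball $B_R$ carries mass at least $\mu/2$. By the $L^3$ bound, for a fixed small $\delta$, the part of $B_R$ within distance $\delta$ of any line carries mass at most $\mu/4$. For unit vectors $\xi$, it follows that

$$
\xi\cdot A\xi=\int g(x,w)\frac{|(v-w)\times\xi|^2}{|v-w|^3}\,dw\ge\frac{\mu\delta^2}{4(|v|+R)^3}\ge c\langle v\rangle^{-3}.
$$

**Step 2: moments.** Let $M_k=\sum_i\int\langle v\rangle^kf_i$ with $k\ge2$. Hölder's inequality with $q=3k/2$ gives

$$
M_k'\lesssim M_k+\sum_i\int\|\langle v\rangle^kf_i\|_{L^1_v}^{1-1/k}\|f_i\|_{L^3_v}^{1/k}\,dx\lesssim M_k+1.
$$

So all moments are bounded. By interpolation, $\langle v\rangle^k\tilde g$ is bounded in $L^\infty_xL^2_v$ for every $k$.

**Step 3: a weighted estimate.** Write $|\varphi|_k=\|\langle v\rangle^k\varphi\|_{L^2}$. If $\varphi$ solves (23) with an added source $\nabla_v\cdot G_1+G_0$, we claim that

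$$
\frac d{dt}|\varphi|_k^2+c|\nabla_v\varphi|_{k-3/2}^2\le C\big(|\varphi|_k^2+|G_1|_{k+3/2}^2+|G_0|_k^2\big).\tag{26}
$$

Test the equation against $\langle v\rangle^{2k}\varphi$. Step 1 and Young's inequality handle the diffusion and source terms. The drift contributes

$$
\int\varphi^2\Big(\tfrac12\mathbf b\cdot\nabla\langle v\rangle^{2k}+4\pi\tilde g\langle v\rangle^{2k}\Big)\lesssim\int\langle v\rangle^{2k}(1+V)\varphi^2,
$$

where $V=\tilde g+(|z|^{-2}\mathbf 1_{|z|<1})*_v\tilde g$. On a unit velocity cube $K$ with centre $v_K$, Step 2 gives $\|V\|_{L^2(K)}\lesssim\langle v_K\rangle^{-3}$. Thus, for each $x$,

$$
\int_KV\varphi^2\lesssim\langle v_K\rangle^{-3}\|\varphi\|_{L^4(K)}^2\le\langle v_K\rangle^{-3}\big(\varepsilon\|\nabla_v\varphi\|_{L^2(K)}^2+C_\varepsilon\|\varphi\|_{L^2(K)}^2\big).
$$

Multiplying by $\langle v_K\rangle^{2k}$, summing over cubes and taking $\varepsilon$ small proves (26).

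**Step 4: conclusion.** Taking $\varphi=f_i$ in (26) bounds $|f_i|_k$ for all $k$. Next take $k=2$ and $\varphi=\partial f_i$, for each of the six coordinate derivatives. Then $|G_0|\le|\nabla_xf_i|$ and $G_1=\partial A\,\nabla_vf_i-f_i\,\partial\mathbf b$. By Step 1 and the Gagliardo–Nirenberg inequality,

$$
\|G_1\|_{L^2(K)}\lesssim\|\nabla_vf_i\|_{L^3(K)}+\|f_i\|_{L^6(K)}\lesssim\|f_i\|_{H^2(K)}^{3/4}\|f_i\|_{L^2(K)}^{1/4}.
$$

Hence $|G_1|_{7/2}^2\le\varepsilon\|\nabla_v^2f_i\|_{L^2}^2+C_\varepsilon|f_i|_{14}^2$. Sum (26) over $\partial$, absorb the $\varepsilon$ term and apply Gronwall's lemma. This gives $f_i\in L^2([0,T_*);L^2_xH^2_v)$, contradicting Proposition 3. ∎

Propositions 3 and 4, together with (21) and (22), prove **Theorem B**. By uniqueness, $x$-independent data give $x$-independent solutions. This proves the existence and monotonicity statements of **Theorem A**.

## 5. Relaxation to equilibrium

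Let $f$ be the global solution of (1). We must rule out a loss of energy at infinite velocity.

Put $\phi=\langle v\rangle^6$ and $W=\sum_im_i\int f_i\phi$, which is comparable to $M_6$. Then

$$
W'=-\frac12\sum_{i,j}c_{ij}\iint\big(\nabla\phi(v)-\nabla\phi(w)\big)\cdot aD_{ij}F_{ij}.
$$

Split the integral with a radial cutoff $\chi(z)$ equal to $1$ for $|z|\le1$ and $0$ for $|z|\ge2$. By Cauchy–Schwarz, the part containing $\chi$ is at most

$$
C\mathcal E^{1/2}\Big(\sum_{i,j}\iint_{|z|\le2}\langle v\rangle^8F_{ij}\Big)^{1/2}\le C(\mathcal EM_2M_6)^{1/2}\le C+C\mathcal EW.
$$

Since $a\nabla\chi=0$, the other part equals $\frac12\sum c_{ij}\iint(1-\chi)K_{ij}F_{ij}$, where

$$
K_{ij}=a:\big(\theta_i\nabla^2\phi(v)+\theta_j\nabla^2\phi(w)\big)-2(\theta_i+\theta_j)\frac{z\cdot(\nabla\phi(v)-\nabla\phi(w))}{|z|^3}.
$$

Fix a small $\delta>0$. If $\langle w\rangle\le\delta\langle v\rangle$, then $\chi=0$ and $K_{ij}=(-12\theta_j+O(\delta))|v|^3$. The region $\langle v\rangle\le\delta\langle w\rangle$ is symmetric. In the remaining region, $(1-\chi)|K_{ij}|\lesssim\langle v\rangle^2\langle w\rangle^2$. So everywhere

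$$
(1-\chi)K_{ij}\le-c\big(\langle v\rangle^3+\langle w\rangle^3\big)+C\langle v\rangle^2\langle w\rangle^2.
$$

It follows that $W'+cM_3\le C+C\mathcal EW$. Since $\int_0^\infty\mathcal E<\infty$, Gronwall's lemma gives $\int_0^tM_3\le C(1+t)$. Hence there are times $t_n\to\infty$ with $M_3(t_n)\le C$ and $\mathcal E(t_n)\to0$.

The functions $\sqrt{f_i(t_n)}$ are bounded in $H^1$. Along a subsequence, $f_i(t_n)\to f_i^\infty$ in $L^1(\langle v\rangle^2dv)\cap L^2$. The conserved quantities and the entropy pass to the limit.

By Cauchy–Schwarz, $\mathcal E(t_n)\to0$ implies $z\times D_{ij}(f_i^\infty\otimes f_j^\infty)=0$ in distributions. In the coordinates $(z,y)$, this is invariance under rotations of $z$, which the heat flow preserves. Therefore the smooth fields $\pi_i=\theta_i\nabla\log(e^{\theta_i\Delta}f_i^\infty)$ satisfy

$$
(v-w)\times\big(\pi_i(v)-\pi_j(w)\big)=0\quad\text{for all }v,w.
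$$

Letting $w\to v$ from every direction shows first that $\pi_i=\pi_j$, and then that $\nabla\pi_i$ is a scalar multiple of the identity. The scalar is constant because mixed partial derivatives commute. So the functions $e^{\theta_i\Delta}f_i^\infty$ are Maxwellians with a common velocity and temperature. Taking Fourier transforms, the same holds for the $f_i^\infty$.

By the conservation laws,

$$
\sum_i\int f_i\log\frac{f_i}{f_i^\infty}=\mathcal H(f(t))-\mathcal H(f^\infty).
$$

The right side is nonincreasing and tends to zero along $t_n$, so it tends to zero as $t\to\infty$. Pinsker's inequality gives convergence in $L^1$. Interpolation with (22) gives convergence in $L^p$ for $p<3$. This completes the proof of **Theorem A**. ∎

## 6. Failure of monotonicity for large mass ratios

We prove **Theorem C**, a finite-mass counterpart of the counterexample in [JWY].

Fix admissible $f$ and $g$. The formulas of Section 2.1 show that, as $m_2/m_1\to\infty$,

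$$
\mathcal D(f,g)\to\int g(w)\,\mathcal D_0(w)\,dw,\qquad
\mathcal D_0(w)=\sum_k\int f\,\partial_k\big(a(v-w)\nabla\log f\big)\cdot\partial_k\nabla\log f\,dv.
$$

The function $\mathcal D_0$ is bounded and continuous. The derivation of (14) used only integration on spheres, so it applies to $\mathcal D_0(0)$ with $F=f(z)$, $S=0$ and no variable $y$. Together with (6), it gives

$$
\mathcal D_0(0)=e(0^+)+\int_0^\infty r\big(\mathbb E|h|^2+\Gamma-p\big)\,dr.
$$

Choose $\log f=-|v|^2/2+\eta\,v_1\chi(|v|)$ with $\chi\in C_c^\infty(0,\infty)$. Then $\tau=\eta\chi\,\Pi e_1$, $h=\eta\chi'\,\Pi e_1$ and $H^\circ=0$. Hence $\Gamma=O(\eta^4)$ and $e(0^+)=0$. After one integration by parts in $r$,

$$
\mathcal D_0(0)=\frac{8\pi}3\eta^2\int_0^\infty re^{-r^2/2}\Big(\chi'^2-\frac{\chi^2}2\Big)dr+O(\eta^3).
$$

Take $\chi(r)=\chi_0(\delta\log r)$, where $\chi_0\in C_c^\infty(\mathbb R)$ and $\chi_0(0)=1$. Then $\int r\chi'^2\,dr=\delta\int\chi_0'^2$, so the integral above tends to $-1/2$ as $\delta\to0$.

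Fix $\delta$, and then $\eta$, so that $\mathcal D_0(0)<0$. Fix a centred isotropic Gaussian $g$ narrow enough that $\int g\mathcal D_0<0$. Then $\mathcal D(f,g)<0$ whenever $m_2/m_1\ge M_*$, for some finite $M_*$.

Let $(f_1,f_2)$ be the solution of (1) with data $(\varepsilon f,g)$, given by Proposition 3. Completing a square shows that

$$
\int\frac{|\nabla f_i(t)|^2}{f_i(t)}\ge\int f_i(t)\,\psi_{f_i(0)},
$$

with equality at $t=0$. Since $Q_{22}(g,g)=0$, formula (4) yields

$$
\liminf_{t\downarrow0}\frac{\mathcal I(t)-\mathcal I(0)}t\ge-2\varepsilon c_{12}(\theta_1+\theta_2)^3\mathcal D(f,g)-O(\varepsilon^2).
$$

The right side is positive for small $\varepsilon$. ∎
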